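\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\srk}{\operatorname{rank}_{\pm}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sign-Rank Beyond the Square Root via Adaptive Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the problem of constructing $N\times N$ sign matrices of large sign-rank. Random matrices have sign-rank $\Omega(N)$, while the best bound for explicit matrices has been Forster's $\sqrt N$. We prove that an explicit matrix has sign-rank $\Omega(N^{1/2+1/486}/\log^{4/3}N)$.

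\smallskip\noindent
The proof resembles the sample-and-shorten method that Eisenbrand, Rothvoss, Russo and Skorupinski introduced for zonotope containment. We put a realization of the matrix in Lewis position and shorten its vectors according to their projections on sampled directions. Comparing the remaining support with the remaining length shows that Forster's bound can be nearly tight only if a small submatrix correlates with a rank-one sign pattern. Bourgain's two-source extractor has no such submatrix.

\smallskip\noindent
We also determine the sign-rank of the Walsh--Hadamard matrix up to a constant factor: it is $\Theta(\sqrt N)$. Thus the spectral norm alone cannot give a better bound, and the unbounded-error communication complexity of inner product is $n/2+O(1)$.
\end{abstract}

\section{Introduction}

The \emph{sign-rank} of a matrix $S\in\{\pm1\}^{N\times N}$ is the smallest dimension in which points and halfspaces can produce its signs:
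\begin{equation}\label{eq:def}
 \srk(S)=\min\bigl\{r:\ \exists\,u_1,\dots,u_N,v_1,\dots,v_N\in\R^r
 \text{ with } S_{ij}\ip{u_i}{v_j}>0 \text{ for all } i,j\bigr\}.
\end{equation}
We call vectors as in \eqref{eq:def} a \emph{realization} of $S$. Up to an additive constant, $\log_2\srk(S)$ is the unbounded-error communication complexity of $S$ \cite{PS}.

A counting argument shows that almost all sign matrices have sign-rank $\Omega(N)$ \cite{AFR}. For a specific matrix, the main tool is the inequality of Forster \cite{Forster},
\begin{equation}\label{eq:forster}
 \srk(S)\ge \frac{N}{\|S\|},
\end{equation}
where $\|S\|$ is the spectral norm. It gives $\sqrt N$ for the Walsh--Hadamard matrix
\[
 H_n=\bigl((-1)^{\ip xy}\bigr)_{x,y\in\{0,1\}^n},\qquad N=2^n.
\]
It never gives more, because every sign matrix has $\|S\|\ge\sqrt N$.

To our knowledge, two questions have been open since Forster's work. Is there an explicit matrix of sign-rank $N^{1/2+c}$ for some $c>0$, or even of sign-rank $\omega(\sqrt N)$? Is $H_n$ such a matrix? We show that the first answer is yes and the second is no.

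\subsection{Results of This Paper}

A family of matrices is \emph{explicit} if it can be constructed deterministically in time polynomial in $N$. Our matrices depend only on a prime $p$, and given $p$, each entry is computable in time polynomial in $\log N$. We write $\|\cdot\|$ for the Euclidean norm of a vector and the spectral norm of a matrix, and $\|\cdot\|_F$ for the Frobenius norm.

\paragraph{A Local Refinement of Forster's Bound.}
For an integer $1\le m\le N$, define the \emph{local bias} of $S$ by
\[
 \eta_m(S)=\max\Bigl\{\frac1{m^2}\sum_{i\in A,\,j\in B}f_iS_{ij}g_j:\
 |A|=|B|=m,\ f\in\{\pm1\}^A,\ g\in\{\pm1\}^B\Bigr\}.
\]
This is the largest correlation of an $m\times m$ submatrix with a rank-one sign pattern. Theorem~\ref{thm:criterion} states that, for every $m\le\|S\|$,
\[
 \srk(S)\ge\frac{N}{2\|S\|}\cdot\eta_m(S)^{-1/3}.
\]

Our focus on large projections follows the zonotope containment algorithm of Eisenbrand, Rothvoss, Russo and Skorupinski \cite{ERRS}. They put the generators of a zonotope in Lewis position, draw a direction, and shorten each generator by a factor determined by its normalized projection. They then compare the support, which largely survives, with a norm that contracts.

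We make a similar comparison for the zonotope generated by the row vectors $u_i$. Forster's proof uses the basic lower bound on its support function in Lewis position. That bound is nearly tight only when a few generators with large projections carry much of the support. Our shortening step isolates these generators. It differs from the one in \cite{ERRS} in three ways: the directions are drawn from the realization rather than from a Gaussian, the vectors with \emph{small} projections are shortened most, and one round suffices.

\paragraph{An Explicit Matrix.}
Let $p$ be an odd prime. Define $\sigma:\F_p\to\{\pm1\}$ to be $+1$ on $\{0,\dots,(p-1)/2\}$ and $-1$ elsewhere, and put
\begin{equation}\label{eq:matrix}
 S_p(x,y)=\sigma(xy+x^2y^2),\qquad x,y\in\F_p^*.
\end{equation}
With $N=p-1$, we prove in Theorem~\ref{thm:explicit} that
\[
 \srk(S_p)=\Omega\bigl(N^{1/2+1/486}/\log^{4/3}N\bigr).
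\]
This exceeds $N^{0.502}$ for large $N$. The gain in the exponent is small, and finding explicit matrices of nearly linear sign-rank remains open.

\paragraph{Walsh--Hadamard Matrices.}
The best earlier upper bound that we know for $\srk(H_n)$ is $O(N^{\log_4 3})=O(N^{0.793})$. It comes from realizing $H_2$ in dimension three and taking Kronecker powers. Theorem~\ref{thm:hadamard} gives
\[
 2^{n/2}\le\srk(H_n)\le 2^{\lceil n/2\rceil}+2^{\lfloor n/2\rfloor}-1.
\]
Hence even the smallest possible spectral norm does not force sign-rank $\omega(\sqrt N)$. Some further hypothesis, such as small local bias, is necessary.

\subsection{Related Work}

Forster's inequality has been extended to weighted matrices \cite{FKLMSS}, to factorization norms \cite{LMSS}, and to matrices with exceptional entries \cite{RS}. These extensions apply to many more functions, but have not produced an explicit bound of order larger than $\sqrt N$. Alon, Moran and Yehudayoff \cite{AMY} obtain larger sign-rank at bounded VC dimension by counting, so those examples are not explicit. Hatami, Hatami, Pires, Tao and Zhao \cite{HHPTZ} compare the standard lower-bound methods and study their limits.

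\paragraph{Lewis Position and Localization.}
Forster's normalization is Lewis position with generators of equal length. Alman, Patel and Servedio \cite{APS} combine it with Gaussian sampling to find regions on which an unknown halfspace is almost constant. Their regions have measure $2^{-\widetilde O(\sqrt r)}$ in dimension $r$, whereas we need measure roughly $1/r$. Our count of closed walks in Lemma~\ref{lem:support} is related to the argument of Arora, Barak and Steurer \cite{ABS} that a graph with many large eigenvalues has a small non-expanding set.

\paragraph{Two-Source Extractors.}
A matrix with small $\eta_m$ for $m\approx\sqrt N$ is essentially a two-source extractor for entropy rate $1/2$. Bourgain \cite{Bourgain} gave the first explicit construction reaching this rate with polynomially small error; see also \cite{Lewko}. The phase $xy+x^2y^2$ and the H\"older argument in Lemma~\ref{lem:bias} are his. Our numerical exponent uses an estimate of Mansfield and Mudgal \cite{MM}. What we add is the implication for sign-rank.

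\section{Sign-Rank of a Matrix with Small Local Bias}\label{sec:criterion}

This section shows how a low-dimensional realization of $S$ leads to a small biased submatrix. Throughout, $r=\srk(S)$, and $m$ is an integer with $1\le m\le\|S\|$. In particular, $r\le N$ and $m\le N$.

\subsection{The Sampling and Shortening Algorithm}

We first normalize the realization, using the following theorem.

\begin{theorem}[Forster \cite{Forster}]\label{thm:position}
Let $u_1,\dots,u_N\in\R^r$, where $N\ge r$, and suppose that any $r$ of these vectors are linearly independent. Then there is an invertible matrix $T$ such that
\[
 \sum_{i=1}^N\frac{(Tu_i)(Tu_i)^\top}{\|Tu_i\|^2}=\frac Nr I.
\]
\end{theorem}

The inequalities in \eqref{eq:def} are strict, so a small perturbation of the $u_i$ gives a realization satisfying the independence hypothesis. Replace $u_i$ by $Tu_i$ and $v_j$ by $T^{-\top}v_j$, and then scale all vectors to unit length. No sign changes, and we obtain
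\begin{equation}\label{eq:position}
 \|u_i\|=\|v_j\|=1\quad\text{for all }i,j,
 \qquad \sum_i u_iu_i^\top=\frac Nr I.
\end{equation}
Up to a common scale, the zonotope $Z=\sum_i[-u_i,u_i]$ is now in Lewis position. Its support function is $h_Z(v)=\sum_i|\ip{u_i}{v}|$.

\begin{algorithm}[H]
\caption{One run of sampling and shortening}\label{alg:run}
\begin{algorithmic}[1]
\State Take a realization of $S$ in $\R^r$ that satisfies \eqref{eq:position}.
\State Draw a pair $(k,\ell)$ with probability proportional to $|\ip{u_k}{v_\ell}|$.
\State $u_i^+\gets|\ip{u_i}{v_\ell}|\,u_i$ for all $i$. \Comment{Shorten the rows}
\State $v_j^+\gets|\ip{u_k}{v_j}|\,v_j$ for all $j$. \Comment{Shorten the columns}
\State \textbf{Return} the vectors $u_i^+$ and $v_j^+$.
\end{algorithmic}
\end{algorithm}

Let $Z^+=\sum_i[-u_i^+,u_i^+]$. We measure the output by its total support and by its total lengths:
\[
 H^+=\sum_j h_{Z^+}(v_j^+)=\sum_{i,j}|\ip{u_i^+}{v_j^+}|,
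 \qquad
 L^+=\Bigl(m+\sum_i\|u_i^+\|\Bigr)\Bigl(m+\sum_j\|v_j^+\|\Bigr).
\]

\begin{proposition}[Single-run guarantee]\label{prop:run}
The output of Algorithm~\ref{alg:run} satisfies
\[
 \frac14\Bigl(\frac{N}{r\|S\|}\Bigr)^3\,\E L^+
 \ \le\ \E H^+\ \le\ 2\eta_m(S)\,\E L^+.
\]
\end{proposition}

Dividing by $\E L^+>0$ and solving for $r$ gives our general lower bound.

\begin{theorem}\label{thm:criterion}
For every $S\in\{\pm1\}^{N\times N}$ and every integer $1\le m\le\|S\|$,
\[
 \srk(S)\ge\frac{N}{2\|S\|\,\eta_m(S)^{1/3}}.
\]
\end{theorem}

To see why the proposition should hold, suppose that $r$, $\|S\|$ and $m$ are all about $\sqrt N$. The spectral bound forces the total length on each side to fall from $N$ to about $\sqrt N$. The rank bound forces the total support to remain at least of order $N$. Thus an inner product has constant absolute value on average, when rows and columns are weighted by their new lengths. These inner products have the signs prescribed by $S$, so rounding the vectors to signs exposes a biased submatrix of side about $\sqrt N$.

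\subsection{Proof of the single-run guarantee}

Put
\[
 M_{ij}=\ip{u_i}{v_j},\qquad W_{ij}=|M_{ij}|=S_{ij}M_{ij},\qquad w=\sum_{i,j}W_{ij}.
\]
The algorithm draws $(k,\ell)$ with probability $W_{k\ell}/w$. For this pair, the new lengths are $\|u_i^+\|=W_{i\ell}\le1$ and $\|v_j^+\|=W_{kj}\le1$. We begin with the support.

\begin{lemma}[Remaining support]\label{lem:support}
We have $\E H^+\ge N^4/(r^3w)$.
\end{lemma}

\begin{proof}
By the definition of the shortened vectors,
\[
 w\,\E H^+=\sum_{k,\ell}W_{k\ell}\sum_{i,j}W_{i\ell}W_{ij}W_{kj}
 =\sum_{i,k}\Bigl(\sum_jW_{ij}W_{kj}\Bigr)^2
 \ge\|MM^\top\|_F^2.
\]
The last step is the triangle inequality in each inner sum. The matrix $MM^\top$ is positive semidefinite and has rank at most $r$. By \eqref{eq:position}, its trace is
\[
 \sum_j v_j^\top\Bigl(\sum_i u_iu_i^\top\Bigr)v_j=\frac{N^2}{r}.
\]
Cauchy--Schwarz on its nonzero eigenvalues gives $\|MM^\top\|_F^2\ge(N^2/r)^2/r$.
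\end{proof}

The spectral norm of $S$ enters through the lengths.

\begin{lemma}[Contraction of lengths]\label{lem:length}
We have $\|W\|\le\|S\|$ and $\E L^+\le4N\|S\|^3/w$.
\end{lemma}

\begin{proof}
Let $x,y\in\R^N$. For $a=1,\dots,r$, define $x^{(a)},y^{(a)}\in\R^N$ by $x^{(a)}_i=x_i(u_i)_a$ and $y^{(a)}_j=y_j(v_j)_a$. Since the $u_i$ and $v_j$ are unit vectors, $\sum_a\|x^{(a)}\|^2=\|x\|^2$ and $\sum_a\|y^{(a)}\|^2=\|y\|^2$. Hence
\[
 x^\top Wy=\sum_a(x^{(a)})^\top Sy^{(a)}
 \le\|S\|\sum_a\|x^{(a)}\|\,\|y^{(a)}\|
 \le\|S\|\,\|x\|\,\|y\|,
\]
which proves the first claim.

Let $\one$ be the all-ones vector. The two total lengths for the pair $(k,\ell)$ are $(W^\top\one)_\ell$ and $(W\one)_k$. Therefore
\[
 w\,\E L^+=(m\one+W\one)^\top W(m\one+W^\top\one)
 \le\|W\|\,(m+\|W\|)^2N\le4N\|S\|^3.\qedhere
\]
\end{proof}

The last ingredient connects vectors of small total length to small submatrices.

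\begin{lemma}[Rounding]\label{lem:round}
For all vectors $a_1,\dots,a_N,b_1,\dots,b_N\in\R^r$ of norm at most one,
\[
 \sum_{i,j}S_{ij}\ip{a_i}{b_j}
 \le2\eta_m(S)\Bigl(m+\sum_i\|a_i\|\Bigr)\Bigl(m+\sum_j\|b_j\|\Bigr).
\]
\end{lemma}

We postpone its proof and first combine the three lemmas.

\begin{proof}[Proof of Proposition~\ref{prop:run}]
Lemmas~\ref{lem:support} and~\ref{lem:length} give the first inequality. For the second, shortening multiplies vectors by nonnegative numbers, so
\[
 |\ip{u_i^+}{v_j^+}|=S_{ij}\ip{u_i^+}{v_j^+}.
\]
Lemma~\ref{lem:round} now gives $H^+\le2\eta_m(S)L^+$ for every sampled pair. Take expectations.
\end{proof}

For the rounding we use Grothendieck's inequality with Krivine's bound $K_G<2$ \cite{Krivine}. It states that, for every real matrix $Q$ and all vectors $\hat a_i,\hat b_j$ of norm at most one,
\begin{equation}\label{eq:grothendieck}
 \sum_{i,j}Q_{ij}\ip{\hat a_i}{\hat b_j}
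 \le2\max_{f_i,g_j\in\{\pm1\}}\sum_{i,j}f_iQ_{ij}g_j.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Set $L_a=m+\sum_i\|a_i\|$ and $L_b=m+\sum_j\|b_j\|$. Write $a_i=\|a_i\|\hat a_i$ and $b_j=\|b_j\|\hat b_j$ with unit vectors $\hat a_i,\hat b_j$.

The vector $(m\|a_i\|/L_a)_i$ lies in the polytope $\{x\in[0,1]^N:\sum_ix_i\le m\}$, whose vertices are integral. So there is a random set $A$ of size at most $m$ with $\Pr[i\in A]=m\|a_i\|/L_a$ for all $i$. Independently, choose a set $B$ of size at most $m$ with $\Pr[j\in B]=m\|b_j\|/L_b$ for all $j$.

For each outcome, enlarge $A$ and $B$ to size $m$ and use zero vectors at the added indices. Applying \eqref{eq:grothendieck} to the resulting submatrix gives
\[
 \sum_{i\in A,\,j\in B}S_{ij}\ip{\hat a_i}{\hat b_j}\le2\eta_m(S)m^2.
\]
The expectation of the left side is $\frac{m^2}{L_aL_b}\sum_{i,j}S_{ij}\ip{a_i}{b_j}$, and the lemma follows.
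\end{proof}

\subsection{Further Remarks}

\begin{remark}[Near equality in Forster's bound]
Theorem~\ref{thm:criterion} can be read as a structure theorem. If $\srk(S)\le KN/\|S\|$, then some square submatrix of side $\lfloor\|S\|\rfloor$ has correlation at least $1/(8K^3)$ with a rank-one sign pattern.
\end{remark}

\begin{remark}[The reach of the criterion]
Every sign matrix satisfies $\eta_m(S)=\Omega(m^{-1/2})$. To see this, choose $g$ at random, choose $f$ optimally, and apply Khintchine's inequality. Consequently, Theorem~\ref{thm:criterion} as stated cannot prove a bound of order larger than $N^{7/12}$.
\end{remark}

\section{Explicit Lower Bounds for Sign-Rank}\label{sec:explicit}

We now apply Theorem~\ref{thm:criterion} to the matrix $S_p$ from \eqref{eq:matrix}. Its entries depend only on the product $xy$, which will control its spectral norm. Its phase is also the inner product of two points on a parabola, which will control its local bias.

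We need two published estimates. Write $e(t)=\exp(2\pi\mathrm it/p)$. The first is Weil's bound \cite{Weil}: for every multiplicative character $\chi$ of $\F_p^*$ and every $h\in\F_p^*$,
\begin{equation}\label{eq:weil}
 \Bigl|\sum_{z\in\F_p^*}\chi(z)\,e(hz+hz^2)\Bigr|\le2\sqrt p.
\end{equation}
For trivial $\chi$, this is a quadratic Gauss sum with one term removed.

For the second estimate, put $\phi(x)=(x,x^2)\in\F_p^2$, and for $A\subseteq\F_p$ let
\[
 J(A)=\bigl|\{x\in A^6:
 \phi(x_1)+\phi(x_2)+\phi(x_3)=\phi(x_4)+\phi(x_5)+\phi(x_6)\}\bigr|.
\]

\begin{theorem}[Mansfield and Mudgal \cite{MM}]\label{thm:energy}
There are absolute constants $c_0,C_0>0$ such that, for every prime $p$, every nonempty $A\subseteq\F_p$ with $|A|\le c_0\sqrt p$ satisfies $J(A)\le C_0|A|^{4-1/9}$.
\end{theorem}

To pass from phases to signs, expand $\sigma(t)=\sum_{h\in\F_p}\widehat\sigma(h)e(ht)$. We have $\widehat\sigma(0)=1/p$. For $0<|h|<p/2$, summing a geometric series gives
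\[
 |\widehat\sigma(h)|\le\frac{2}{p\,|\sin(\pi h/p)|}\le\frac1{|h|}.
\]
Thus, with $E_h(x,y)=e\bigl(h\ip{\phi(x)}{\phi(y)}\bigr)$ for $x,y\in\F_p^*$,
\begin{equation}\label{eq:expansion}
 S_p=\frac1p\one\one^\top+\sum_{h\ne0}\widehat\sigma(h)E_h,
 \qquad \sum_{h\ne0}|\widehat\sigma(h)|=O(\log p).
\end{equation}

\begin{lemma}\label{lem:spectral}
We have $\|S_p\|=O(\sqrt p\log p)$.
\end{lemma}

\begin{proof}
Fix $h\ne0$. For a multiplicative character $\chi$, the substitution $z=xy$ gives
\[
 \sum_{y\in\F_p^*}E_h(x,y)\chi(y)
 =\overline{\chi(x)}\sum_{z\in\F_p^*}\chi(z)\,e(hz+hz^2).
\]
The characters form an orthogonal basis of vectors of equal length, and conjugation permutes them. The singular values of $E_h$ are therefore the absolute values in \eqref{eq:weil}. So $\|E_h\|\le2\sqrt p$, and \eqref{eq:expansion} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:bias}
Let $m=\Theta(\sqrt p)$ and fix $\varepsilon\in(0,1)$. Suppose that $J(A)=O(m^{4-\varepsilon})$ for all $A\subseteq\F_p$ of size $m$. Then $\eta_m(S_p)=O(p^{-\varepsilon/18}\log p)$.
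\end{lemma}

\begin{proof}
Fix $h\ne0$, sets $A,B\subseteq\F_p^*$ of size $m$, and signs $f,g$. Put
\[
 F(y)=\sum_{x\in A}f_xE_h(x,y),\qquad \Sigma=\sum_{y\in B}g_yF(y).
\]
Choose complex numbers $\theta_y$ of modulus one with $|F(y)|^3=\theta_yF(y)^3$. For $\xi\in\F_p^2$, define
\[
 G(\xi)=\sum_{y\in B}\theta_y\,e\bigl(h\ip{\xi}{\phi(y)}\bigr),
\]
and let $R(\xi)$ count the triples in $A^3$ with $\phi(x_1)+\phi(x_2)+\phi(x_3)=\xi$. Applying H\"older's inequality and expanding the cube, we get
\[
 |\Sigma|^3\le m^2\sum_{y\in B}\theta_yF(y)^3\le m^2\sum_\xi R(\xi)|G(\xi)|.
\]
We have $\sum_\xi R(\xi)=m^3$ and $\sum_\xi R(\xi)^2=J(A)$. Orthogonality of additive characters gives $\sum_\xi|G(\xi)|^6\le p^2J(B)$. Now apply H\"older's inequality with exponents $3/2,6,6$ to the product $R^{2/3}\cdot R^{1/3}\cdot|G|$. This yields
\[
 |\Sigma|^3\le m^4\bigl(p^2J(A)J(B)\bigr)^{1/6}.
\]
Consequently,
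\[
 \Bigl(\frac{|\Sigma|}{m^2}\Bigr)^{18}
 \le\frac{p^2J(A)J(B)}{m^{12}}
 =O(p^2m^{-4-2\varepsilon})=O(p^{-\varepsilon}).
\]
The bound is uniform in $h,A,B,f,g$. Substituting it into \eqref{eq:expansion} gives $\eta_m(S_p)\le1/p+O(p^{-\varepsilon/18}\log p)$.
\end{proof}

Both quantities in Theorem~\ref{thm:criterion} are now bounded, and we obtain the main result.

\begin{theorem}\label{thm:explicit}
For odd primes $p$ and $N=p-1$, the $N\times N$ matrix $S_p$ satisfies
\[
 \srk(S_p)=\Omega\Bigl(\frac{N^{1/2+1/486}}{\log^{4/3}N}\Bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $p$ is large and that $c_0\le1/2$ in Theorem~\ref{thm:energy}. Set $m=\lfloor c_0\sqrt p\rfloor$, so that $1\le m\le\sqrt N\le\|S_p\|$. By Theorem~\ref{thm:energy}, Lemma~\ref{lem:bias} applies with $\varepsilon=1/9$. Together with Lemma~\ref{lem:spectral} and Theorem~\ref{thm:criterion}, it gives
\[
 \srk(S_p)
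 =\Omega\Bigl(\frac{p}{\sqrt p\log p}\cdot\frac{p^{\varepsilon/54}}{\log^{1/3}p}\Bigr)
 =\Omega\Bigl(\frac{p^{1/2+\varepsilon/54}}{\log^{4/3}p}\Bigr).\qedhere
\]
\end{proof}

\begin{remark}[Arbitrary sizes]
For any large $N$, find a prime $p\in(N/2,N]$ by exhaustive search and pad $S_p$ with $+1$ entries. Padding cannot decrease sign-rank, so the same bound holds for explicit matrices of every size.
\end{remark}

\begin{remark}[Dependence on the arithmetic input]\label{rem:input}
Any fixed $\varepsilon>0$ in Lemma~\ref{lem:bias} gives a polynomial improvement over $\sqrt N$. Appendix~\ref{app:energy} derives $\varepsilon=1/11$ from a point--line incidence theorem. This gives the exponent $1/2+1/594$ without using Theorem~\ref{thm:energy}.
\end{remark}

\section{Sign-Rank of Walsh--Hadamard Matrices}\label{sec:hadamard}

Section~\ref{sec:criterion} shows that near equality in Forster's bound requires a small submatrix with a simple sign pattern. We now prove a statement in the other direction: a matrix tiled by simple submatrices has small sign-rank. This determines the order of $\srk(H_n)$.

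\subsection{Gluing Blocks}

Suppose that a matrix consists of $a\times b$ blocks, each of sign-rank at most $d$. Giving every block its own coordinates uses $dab$ dimensions. We instead let all blocks on an antidiagonal share their coordinates, and use quadratic weights to make the intended term dominate. Similar weights appear in Strassen's degeneration of the matrix multiplication tensor \cite{Strassen}.

\begin{lemma}\label{lem:glue}
Partition the rows of a sign matrix $S$ into classes $R_0,\dots,R_{a-1}$ and its columns into classes $C_0,\dots,C_{b-1}$. If every block $R_s\times C_t$ has sign-rank at most $d$, then
\[
 \srk(S)\le d(a+b-1).
\]
\end{lemma}

\begin{proof}
Realize the block $R_s\times C_t$ by unit vectors $u_i^{(t)}\in\R^d$ for $i\in R_s$ and $v_j^{(s)}\in\R^d$ for $j\in C_t$. There are finitely many entries, so there is a $\rho>0$ such that, for all $s,t$,
\[
 S_{ij}\ip{u_i^{(t)}}{v_j^{(s)}}\ge\rho\qquad(i\in R_s,\ j\in C_t).
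\]
Set $u_i^{(t)}=0$ for $t\notin\{0,\dots,b-1\}$ and $v_j^{(s)}=0$ for $s\notin\{0,\dots,a-1\}$. Choose $\tau\in(0,1)$ with $(a+b)\tau^2<\rho$.

For $i\in R_s$ and $j\in C_t$, define vectors in $(\R^d)^{a+b-1}$ by
\[
 U_i=\bigl(\tau^{(c-2s)^2}u_i^{(c-s)}\bigr)_{c=0}^{a+b-2},
 \qquad
 V_j=\bigl(\tau^{(c-2t)^2}v_j^{(c-t)}\bigr)_{c=0}^{a+b-2}.
\]
Here $U_i$ depends only on $i$, and $V_j$ only on $j$. The identity
\[
 (c-2s)^2+(c-2t)^2=2(s-t)^2+2(c-s-t)^2
\]
gives
\[
 S_{ij}\ip{U_i}{V_j}
 =\tau^{2(s-t)^2}\sum_{c=0}^{a+b-2}\tau^{2(c-s-t)^2}\,
 S_{ij}\ip{u_i^{(c-s)}}{v_j^{(c-t)}}.
\]
The term $c=s+t$ of the sum equals $S_{ij}\ip{u_i^{(t)}}{v_j^{(s)}}\ge\rho$. Every other term has absolute value at most $\tau^2$. The sum is therefore positive, so the vectors $U_i,V_j$ realize $S$.
\end{proof}

\subsection{A Matching Upper Bound}

Kronecker products have a tiling of the required kind.

\begin{corollary}\label{cor:kronecker}
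If $P$ is a sign matrix with $a$ rows and $Q$ is a sign matrix with $b$ columns, then $\srk(P\otimes Q)\le a+b-1$.
\end{corollary}

\begin{proof}
The entry in row $(x,x')$ and column $(y,y')$ is $P_{xy}Q_{x'y'}$. Group the rows by $x$ and the columns by $y'$. Within a block, $P_{xy}$ depends only on the column and $Q_{x'y'}$ only on the row. Every block thus has rank one, and Lemma~\ref{lem:glue} applies with $d=1$.
\end{proof}

\begin{theorem}\label{thm:hadamard}
For every $n\ge1$,
\[
 2^{n/2}\le\srk(H_n)\le2^{\lceil n/2\rceil}+2^{\lfloor n/2\rfloor}-1.
\]
\end{theorem}

\begin{proof}
The lower bound is Forster's inequality \eqref{eq:forster}. For the upper bound, apply Corollary~\ref{cor:kronecker} to $H_n=H_{\lceil n/2\rceil}\otimes H_{\lfloor n/2\rfloor}$.
\end{proof}

\begin{remark}[The quadratic term in $S_p$ is needed]
The matrix $(\sigma(xy))_{x,y\in\F_p^*}$ has sign-rank $O(\sqrt p)$. Split $\{1,\dots,p-1\}$ into $O(\sqrt p)$ intervals of at most $\sqrt p$ elements. On a block, write $x=x_0+\alpha$ and $y=y_0+\beta$ with $0\le\alpha,\beta<\sqrt p$. Then $xy$ is congruent modulo $p$ to
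\[
 D_{\alpha\beta}=\bigl((x_0y_0+\alpha y_0)\bmod p\bigr)+(x_0\beta\bmod p)+\alpha\beta.
\]
The real matrix $D$ has rank at most three and entries in $\{0,\dots,3p-1\}$. On this range, $\sigma$ changes sign five times, so it is the sign of a polynomial of degree five. Applying that polynomial entrywise to $D$ gives a matrix of rank $O(1)$. Lemma~\ref{lem:glue} now proves the claim.
\end{remark}

\section{Sign-Rank and Unbounded-Error Communication}

For $f:\{0,1\}^n\times\{0,1\}^n\to\{\pm1\}$, let $\mathrm{UPP}(f)$ be the least cost of a private-coin protocol that is correct with probability greater than $1/2$ on every input. Paturi and Simon \cite{PS} proved that
\[
 \mathrm{UPP}(f)=\log_2\srk\bigl((f(x,y))_{x,y}\bigr)+O(1).
\]

\paragraph{Implications for Explicit Functions.}
For $n\ge2$, fix a prime $p\in(2^{n-1},2^n]$ and read $n$-bit strings as integers modulo $p$. The matrix of $f_n(x,y)=\sigma(xy+x^2y^2)$ contains $S_p$. Theorems~\ref{thm:explicit} and~\ref{thm:hadamard} therefore give the following comparison with the inner product function $\mathrm{IP}_n$.

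\begin{corollary}
We have
\[
 \mathrm{UPP}(f_n)\ge\Bigl(\frac12+\frac1{486}\Bigr)n-O(\log n),
 \qquad
 \mathrm{UPP}(\mathrm{IP}_n)=\frac n2+O(1).
\]
\end{corollary}

\paragraph{Implications for XOR Lemmas.}
Let $f^{\oplus2}$ be the product of two copies of $f$ on disjoint inputs. Its matrix is a Kronecker square, so Corollary~\ref{cor:kronecker} gives $\mathrm{UPP}(f^{\oplus2})\le n+O(1)$ for every $f$. On the other hand, almost every $f$ satisfies $\mathrm{UPP}(f)\ge n-O(1)$ \cite{AFR}. For these functions, computing the XOR of two copies costs only a constant number of bits more than computing one copy.

\appendix

\section{Omitted Proof from Section~\ref{sec:explicit}}\label{app:energy}

We prove the estimate mentioned in Remark~\ref{rem:input}. It is weaker than Theorem~\ref{thm:energy}, and the reduction to incidences follows Bourgain \cite{Bourgain}. We use the following theorem of Stevens and de Zeeuw \cite{SZ}. There is an absolute constant $c>0$ such that $\mu$ points and $\nu$ lines in $\F_p^2$ have $O((\mu\nu)^{11/15})$ incidences whenever
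\[
 \mu^{7/8}<\nu<\mu^{8/7}\qquad\text{and}\qquad \mu^{-2}\nu^{13}\le cp^{15}.
\]

\begin{lemma}
If $p$ is odd and $A\subseteq\F_p$ has size $m\le\sqrt p$, then $J(A)=O(m^{4-1/11})$.
\end{lemma}

\begin{proof}
We may assume that $m$, and hence $p$, is large. Let $R(s,t)$ count the triples $(x,y,z)\in A^3$ with $\phi(x)+\phi(y)-\phi(z)=(s,t)$. Then $\sum R=m^3$ and $\sum R^2=J(A)$. Also $R\le2m$, since $s,t,z$ determine the unordered pair $\{x,y\}$.

Eliminating $z$ gives $t+s^2=2(x+y)s-2xy$. Thus the point $(s,t+s^2)$ lies on at least $R(s,t)/2$ of the lines
\[
 Y=2(x+y)X-2xy,\qquad x,y\in A.
\]
There are $\nu=m(m+1)/2\le m^2\le p$ distinct such lines.

Pairs $(s,t)$ with $R(s,t)\le m^{10/11}$ contribute at most $m^{3+10/11}$ to $J(A)$. For each $k=2^jm^{10/11}\le2m$ with $j\ge0$, let $\mu_k$ count the pairs with $k<R(s,t)\le2k$. They contribute at most $4k^2\mu_k$, and $\mu_k\le m^3/k\le m^{23/11}$.

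The values of $k$ with $\mu_k\le\nu^{7/8}$ contribute $O(m^2\cdot m^{7/4})=O(m^{15/4})$ in total. For every other $k$, the incidence theorem applies, because
\[
 \nu<\mu_k^{8/7},\qquad \mu_k^{7/8}\le m^{161/88}<\nu,\qquad \nu^{13}\le p^{13}\le cp^{15}.
\]
It gives $k\mu_k=O((\mu_km^2)^{11/15})$, and hence $k^2\mu_k=O(m^{11/2}k^{-7/4})$. Summing over $k$ yields $O(m^{11/2-35/22})=O(m^{43/11})$. Each of the three contributions is $O(m^{4-1/11})$.
\end{proof}

\end{document}
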